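\documentclass[11pt,reqno,oneside,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\p}{\partial}

\title[Recovery of a sound-hard obstacle at a single bistatic angle]{Recovery of a sound-hard obstacle from scattering data at a single bistatic angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse acoustic scattering problem of determining a sound-hard obstacle in three dimensions with one transmitter and one receiver. The two are moved around the obstacle while the angle between them is kept fixed, and the frequency ranges over an open interval. We prove that, for every angle strictly between $0$ and $\pi$, these far-field data determine every smooth obstacle with connected exterior. No convexity or visibility condition is imposed. At the angle $0$, which is backscattering, the same uniqueness holds if the plane wave is replaced by the difference beam of a split-beam transducer. For plane-wave backscattering we prove it for obstacles lying between two concentric balls whose radii have ratio $7/4$, and we leave the general case open. The main tool is the first radiative term of the low-frequency expansion, evaluated at complex directions.
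\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the recovery of an unknown rigid body from its acoustic echoes. In sonar and in ultrasonic testing, one rarely has receivers on all sides of the target. Usually a single receiver travels with the transmitter, so that each incident wave is observed in one direction only. The classical uniqueness proofs do not apply to such data. They start from Rellich's lemma, and for this they need the whole far-field pattern of at least one scattered wave. We begin with the mathematical formulation.

By an \emph{obstacle} we mean a nonempty bounded open set $D\subset\RR^3$ of class $C^\infty$ such that $D^e:=\RR^3\setminus\overline D$ is connected. It may have several components, and each may have any genus. Let $\nu$ be the unit normal to $\p D$ pointing into $D^e$. For a wavenumber $k>0$ and an incident direction $d\in\Sph$, the total field $u=e^{ikd\cdot x}+u^s$ solves
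\begin{equation}\label{eq:direct}
\Delta u+k^2u=0\ \ \mbox{in } D^e,\qquad \p_\nu u=0\ \ \mbox{on } \p D,\qquad
\lim_{r\to\infty}r(\p_ru^s-iku^s)=0,
\end{equation}
where $r=|x|$. The far-field pattern $u^\infty$ is defined by
\[
u^s(x)=\frac{e^{ikr}}{r}\Big\{u^\infty(\hat x,d,k)+\Ocal(r^{-1})\Big\},\qquad \hat x=x/r,
\]
and we put
\[
A(d,d',k):=4\pi u^\infty(-d',d,k).
\]
Thus the transmitter lies in the direction $-d$ and the receiver in the direction $-d'$. The angle $\alpha$ between them is called the bistatic angle. The inverse problem is to recover $D$ from
\begin{equation}\label{eq:data}
A(d,d',k)\quad\mbox{for}\quad d\cdot d'=\cos\alpha,\quad k\in I,
\end{equation}
where $\alpha$ is fixed and $I\subset(0,\infty)$ is a nonempty open interval. Equivalently, the transmitter and the receiver stand still and the obstacle is presented in all orientations. The case $\alpha=0$ is backscattering. For $\alpha=\pi$ uniqueness fails, because the data do not change when $D$ is translated. Since $A$ is real analytic, it is enough to know \eqref{eq:data} on a nonempty open set of orientations.

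Uniqueness is well understood when whole far-field patterns are available. A sound-hard obstacle is determined by all incident directions at one frequency \cite{KK,CK}. For one incident direction and an interval of frequencies we refer to \cite{LiuLiu}, and to \cite{DLL} for Maxwell's system. Much less is known for one receiver. Majda \cite{Majda76,Majda77} showed that high-frequency data determine a convex obstacle, and the convex hull of a general one. Kress and Rundell \cite{KR} obtained local results near a disk. Christiansen \cite{Chr} recovered certain real analytic obstacles from one or two pairs of directions, and a recovery scheme for polyhedra is given in \cite{LiLiu15}. The recent uniqueness theorems of \cite{LLS,LiLiu26} also recover the boundary condition, but they require convexity, and \cite{LiLiu26} describes uniqueness from backscattering as largely open. These global results rest on specular reflection, which does not see the parts of the boundary that are hidden in a cavity or a bent tunnel. We know of no earlier uniqueness theorem for general smooth obstacles from the data \eqref{eq:data}, at any angle.

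We prove in Theorem~\ref{thm:angle} that for every $\alpha\in(0,\pi)$, however small, the data \eqref{eq:data} determine every obstacle. For $\alpha=0$ we have two results. Theorem~\ref{thm:beam} states that every obstacle is determined by the monostatic echoes of difference beams, which are the first angular derivatives of plane waves. Theorem~\ref{thm:back} states that ordinary backscattering data distinguish $D$ from all other obstacles if $D$ lies between two concentric balls whose radii have ratio $7/4$. Between the two spheres the geometry of $D$ is arbitrary. We do not settle plane-wave backscattering for the remaining obstacles.

Let us describe the argument. The difference between the scattering amplitudes at $k$ and at $-k$ is quadratic in the scattered field, by the generalised optical theorem. At low frequency we may let the directions tend to infinity in the complex sphere, so that the plane waves converge to harmonic exponentials. Only the dipole term of the quadratic expression survives in this limit. It gives an algebraic identity for the potentials of uniform flow past $D$. Together with the static limit of the data, this identity determines the potentials unless $D$ is extremal for Schiffer's inequality on the virtual mass \cite{Schiffer}. The extremal obstacles are treated separately. The last step, from a static Neumann potential to the obstacle, is the energy argument used in \cite{LiuLiu} and \cite[Theorem 4.1]{DLL}. For classical low-frequency scattering we refer to \cite{DK}.

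Section 2 collects the facts that we need about the direct problem. In Section 3 we study it at low frequencies and at imaginary wavenumbers. The uniqueness theorems are stated and proved in Section 4.

\section{Preliminaries on the exterior problem}

All dot products and pairings below are bilinear, without complex conjugation. We write $e_\eta(x):=e^{\eta\cdot x}$ for $\eta\in\CC^3$, and
\[
\Ccal:=\{\zeta\in\CC^3\setminus\{0\};\ \zeta\cdot\zeta=0\}.
\]
This is a connected complex surface. Its tangent plane at $\zeta$ is $\zeta^\perp=\{b\in\CC^3;\ b\cdot\zeta=0\}$. This plane contains $\zeta$, and $b\cdot b\ne0$ for $b\in\zeta^\perp\setminus\CC\zeta$.

\subsection{The Dirichlet-to-Neumann map}

Let $B_R=\{|x|<R\}$ contain $\overline D$, and put $S:=\p B_R$ and $\Omega:=B_R\setminus\overline D$. Let $\Pi_l$ be the projection onto the spherical harmonics of degree $l$ on $S$. The reverse Bessel polynomials are defined by
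\begin{equation}\label{eq:bessel}
\vartheta_0=1,\qquad \vartheta_1=1+z,\qquad \vartheta_{l+1}=(2l+1)\vartheta_l+z^2\vartheta_{l-1}.
\end{equation}
For $k\in\CC$, a solution of $\Delta w+k^2w=0$ in $\{r>R\}$ is called \emph{$k$-outgoing} if its spherical harmonic coefficients of degree $l$ are multiples of $r^{-l-1}e^{ikr}\vartheta_l(-ikr)$. For $k\neq0$ this function is a multiple of the spherical Hankel function $h_l^{(1)}(kr)$. An outgoing solution satisfies $\p_rw=\Lambda(k)w$ on $S$, where
\begin{equation}\label{eq:dtn}
\Lambda(k)=\sum_{l\geq0}\lambda_l(k)\Pi_l,\qquad
R\lambda_l(k)=l-\frac{\vartheta_{l+1}(z)}{\vartheta_l(z)},\qquad z=-ikR.
\end{equation}
Let $Z$ be the set of $k$ at which some $\vartheta_l(-ikR)$ vanishes. It lies in the open lower half-plane. By the large order asymptotics of the Hankel functions, $Z$ is closed and discrete, and $R\lambda_l(k)=-(l+1)+\Ocal(1)$ as $l\to\infty$, locally uniformly in $k$. Hence $\Lambda(k):H^{1/2}(S)\to H^{-1/2}(S)$ is symmetric and holomorphic on $\CC\setminus Z$, and $\Lambda(k)-\Lambda(0)$ is compact.

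From \eqref{eq:bessel} we have $R\lambda_0=-1-z$ and $R\lambda_1=-2-z^2/(1+z)$. By induction, the odd part of $\vartheta_{l+1}/\vartheta_l$ is $\Ocal(z^{2l+1})$. Comparing Taylor coefficients at $k=0$, we obtain
\begin{equation}\label{eq:odd}
\Lambda(k)-\Lambda(-k)=2ik\,\Pi_0+2ik^3R^2\,\Pi_1+\Ocal(k^5)
\end{equation}
in the operator norm.

We shall use the Wronskian $[u,v]:=\int_S(u\,\p_rv-v\,\p_ru)\,ds$, and the following form of Rellich's lemma.

\begin{lem}\label{le:rellich}
Let $w$ be $k$-outgoing and smooth up to $S$. Suppose either that $k\neq0$ and $[w,e_{ikd}]=0$ for all $d\in\Sph$, or that $k=0$ and $[w,e_\zeta]=0$ for all $\zeta\in\Ccal$. Then $w=0$.
\end{lem}

\begin{proof}
Let $Y_l$ be a spherical harmonic of degree $l$. In the first case, integration against $Y_l(d)$ gives $[w,j_l(kr)Y_l]=0$. In the second case $[w,r^lY_l]=0$, because the powers $(\zeta\cdot x)^l$, $\zeta\in\Ccal$, span the homogeneous harmonic polynomials of degree $l$. The regular and the outgoing radial solutions are linearly independent, so all coefficients of $w$ vanish.
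\end{proof}

\subsection{The scattering form}

Let $\Lcal(k):H^1(\Omega)\to H^1(\Omega)'$ be the operator of the symmetric form
\[
a_k(u,v):=\int_\Omega(\nabla u\cdot\nabla v-k^2uv)\,dx-\int_Sv\,\Lambda(k)u\,ds.
\]
The operator $\Lcal(0)$ is coercive and $\Lcal(k)-\Lcal(0)$ is compact. By the analytic Fredholm theorem, $\Lcal(k)^{-1}$ is meromorphic on $\CC\setminus Z$. It has no poles in $\operatorname{Im}k\geq0$, by uniqueness for the exterior Neumann problem \cite{CK}. The elements of $\ker\Lcal(k)$ extend to $k$-outgoing solutions in $D^e$ with zero Neumann data on $\p D$.

Let $U$ be an entire solution of $\Delta U+k^2U=0$, and define
\[
\ell_U(v):=\int_S\big(\p_rU-\Lambda(k)U\big)v\,ds.
\]
Then $\ell_U(w)=[w,U]$ for $k$-outgoing $w$. The total field generated by $U$ is $u=\Lcal(k)^{-1}\ell_U$, and $u^s=u-U$ is $k$-outgoing. For a second entire solution $V$ we define
\begin{equation}\label{eq:T}
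T_k(U,V):=[u^s,V]=\ell_V\big(\Lcal(k)^{-1}\ell_U\big)-\ell_V(U).
\end{equation}
Since $\ell_V(U)-\ell_U(V)=[U,V]=0$, the form $T_k$ is symmetric. Green's formula gives
\begin{equation}\label{eq:Tbdry}
T_k(U,V)=\int_{\p D}u\,\p_\nu V\,ds,
\end{equation}
so $T_k$ does not depend on $R$. The usual representation of the far-field pattern \cite{CK} reads
\begin{equation}\label{eq:AT}
A(d,d',k)=T_k(e_{ikd},e_{ikd'}).
\end{equation}
This formula continues $A$ meromorphically to $k\in\CC\setminus Z$.

\section{Low frequency expansion and imaginary wavenumbers}

Let $\psi=(\psi_1,\psi_2,\psi_3)$ consist of the scattered fields generated at $k=0$ by the coordinate functions. Thus
\[
\Delta\psi=0\ \ \mbox{in } D^e,\qquad \p_\nu\psi=-\nu\ \ \mbox{on }\p D,\qquad \psi(x)\to0\ \ \mbox{as } r\to\infty.
\]
The \emph{dipole moment} induced by an entire harmonic function $U$ is the vector
\[
P(U):=\big(T_0(U,x_m)\big)_{m=1}^3=[\psi,U].
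\]
Evaluating $[u^s,x_m]$ in spherical harmonics, we find that the static scattered field of $U$ satisfies
\begin{equation}\label{eq:dipole}
\Pi_1u^s=\frac{P(U)\cdot\hat x}{4\pi R^2}\quad\mbox{on } S.
\end{equation}
We put $p(\zeta):=[\psi,e_\zeta]$. This is an entire function of $\zeta\in\CC^3$, and it equals $P(e_\zeta)$ on $\Ccal$. By \eqref{eq:Tbdry},
\begin{equation}\label{eq:M}
p(\zeta)=M\zeta+\Ocal(|\zeta|^2),\qquad
M_{mn}=T_0(x_m,x_n)=|D|\,\delta_{mn}+\int_{D^e}\nabla\psi_m\cdot\nabla\psi_n\,dx.
\end{equation}
In particular, $M$ is real, symmetric and positive definite.

The first lemma identifies the leading radiative term.

\begin{lem}\label{le:radiative}
For small $k>0$, let $U_k$ and $V_k$ be entire solutions of the Helmholtz equation with wavenumber $k$. Suppose that they converge in $C^1_{loc}(\RR^3)$ to $U_0$ and $V_0$ as $k\to0$. Then $T_{k}(U_k,V_k)\to T_0(U_0,V_0)$, and
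\begin{equation}\label{eq:radiative}
\lim_{k\to0}\frac{T_k(U_k,V_k)-T_{-k}(U_k,V_k)}{k^3}=\frac{i}{6\pi}\,P(U_0)\cdot P(V_0).
\end{equation}
\end{lem}

\begin{proof}
Let $u=U_k+u^s$ and $v=V_k+v^s$ be the total fields for which $u^s$ is $k$-outgoing and $v^s$ is $(-k)$-outgoing. Both $\Lambda(k)$ and $\Lcal(k)^{-1}$ are holomorphic near $0$. So $u^s$ and $v^s$ converge in $H^1(\Omega)$ to the static scattered fields of $U_0$ and $V_0$. This proves the first assertion.

The fields $u$ and $v$ satisfy the same equation and the same boundary condition, so $[u,v]=0$. Also $[U_k,V_k]=0$. Expanding $[u,v]$ and using the symmetry of $T_{-k}$, we get
\begin{equation}\label{eq:optical}
T_k(U_k,V_k)-T_{-k}(U_k,V_k)=-[u^s,v^s]=\int_Sv^s\big(\Lambda(k)-\Lambda(-k)\big)u^s\,ds.
\end{equation}
By the divergence theorem,
\[
\lambda_0(k)\int_Su^s\,ds=\int_S\p_ru^s\,ds=k^2\Big(\int_{B_R}U_k\,dx-\int_\Omega u\,dx\Big).
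\]
As $\lambda_0(0)=-1/R$, this shows that $\Pi_0u^s=\Ocal(k^2)$. In the same way $\Pi_0v^s=\Ocal(k^2)$. By \eqref{eq:odd}, the right-hand side of \eqref{eq:optical} is therefore
\[
2ik^3R^2\int_S\Pi_1u^s\,\Pi_1v^s\,ds+\Ocal(k^5).
\]
By \eqref{eq:dipole}, the integral converges to $P(U_0)\cdot P(V_0)/(12\pi R^2)$.
\end{proof}

The next lemma concerns the exceptional case in the proof of Theorem~\ref{thm:angle}.

\begin{lem}\label{le:extremal}
If $\zeta\cdot p(\zeta)=0$ for all $\zeta\in\Ccal$, then $\psi-x/2$ is locally constant on $\p D$.
\end{lem}

\begin{proof}
The Wronskian of two functions that are harmonic near $S$ does not change when both are translated by a small vector. Hence $[\psi_m,\p_me_\zeta]=-[\p_m\psi_m,e_\zeta]$, and
\[
[\operatorname{div}\psi,e_\zeta]=-\zeta\cdot p(\zeta)=0,\qquad\zeta\in\Ccal.
\]
By Lemma~\ref{le:rellich} and analyticity, $\operatorname{div}\psi=0$ in $D^e$. Put $J:=\int_{D^e}|\nabla\psi|^2dx$. Using Green's formula, the divergence theorem, \eqref{eq:dipole} and \eqref{eq:M} in turn, we obtain
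\[
J=\int_{\p D}\psi\cdot\nu\,ds=\int_S\psi\cdot\hat x\,ds=\tfrac13\operatorname{tr}M=|D|+\tfrac13J.
\]
Thus $J=\frac32|D|$.

Let $N(x):=\int_D(4\pi|x-y|)^{-1}dy$ and $w:=-\frac32\nabla N\in H^1(\RR^3)^3$. Then $\operatorname{div}w=\frac32$ in $D$. Plancherel's theorem and Green's formula give
\[
\int_{\RR^3}|\nabla w|^2dx=\tfrac94|D|,\qquad
\int_{D^e}\nabla\psi:\nabla w\,dx=\int_{\p D}w\cdot\nu\,ds=\tfrac32|D|.
\]
With $I_3$ the identity matrix, it follows that
\begin{equation}\label{eq:schiffer}
\int_{D^e}|\nabla\psi-\nabla w|^2dx+\int_D\big|\nabla w-\tfrac12I_3\big|^2dx=J-\tfrac32|D|.
\end{equation}
The right-hand side is zero. So $\psi-w$ is constant in $D^e$, and $w-x/2$ is locally constant in $D$. The two traces of $w$ on $\p D$ agree, and the lemma follows.
\end{proof}

\begin{rem}
The identity \eqref{eq:schiffer} holds for every obstacle and gives Schiffer's inequality $J\geq\frac32|D|$ \cite{Schiffer}. The use of the Newtonian potential in the case of equality is familiar from the P\'olya--Szeg\H{o} and Eshelby problems \cite{KM,LPLiu}. We shall not need a classification of the extremal sets.
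\end{rem}

We turn to imaginary wavenumbers. The following lemma is a version of Majda's recovery of the convex hull \cite{Majda77}. On the imaginary axis it can be proved by the maximum principle.

\begin{lem}\label{le:hull}
Let $d,d'\in\Sph$ with $d+d'\neq0$. Then
\[
\lim_{\kappa\to+\infty}\frac1\kappa\log\big|A(-d,-d',i\kappa)\big|=h:=\max_{x\in\overline D}\,(d+d')\cdot x.
\]
\end{lem}

\begin{proof}
Let $\kappa\geq1$ and $U:=e_{\kappa d}$, and let $u=U+u^s$ be the total field at $k=i\kappa$. It is real, and $u^s$ and $\nabla u^s$ are $\Ocal(e^{-\kappa r})$ at infinity. By \eqref{eq:Tbdry} and \eqref{eq:AT},
\begin{equation}\label{eq:laplace}
A(-d,-d',i\kappa)=\kappa\int_{\p D}\frac uU\,(d'\cdot\nu)\,e^{\kappa(d+d')\cdot x}\,ds.
\end{equation}
Since $u\geq u^s$, a negative infimum of $u$ would be attained. The maximum principle and Hopf's lemma exclude this, so $u\geq0$.

For $0<\theta<1$ put $w:=U^{-\theta}u^s\in H^1(D^e)$. Multiplying the equation for $u^s$ by $U^{-2\theta}u^s$ and integrating by parts, we obtain
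\[
\int_{D^e}\big(|\nabla w|^2+(1-\theta^2)\kappa^2w^2\big)dx=\kappa\int_{\p D}(d\cdot\nu)\,U^{1-\theta}w\,ds.
\]
The trace theorem gives $\|w\|_{L^2(\p D)}\leq C_\theta\kappa e^{(1-\theta)\kappa R}$. Now $u/U=1+U^{\theta-1}w$, and $\theta$ can be taken arbitrarily close to $1$. Hence $\|u/U\|_{L^2(\p D)}\leq e^{o(\kappa)}$, and \eqref{eq:laplace} is at most $e^{\kappa h+o(\kappa)}$ in modulus.

At every point of $\overline D$ where the maximum $h$ is attained, the normal is $\nu_0:=(d+d')/|d+d'|$. We have $d\cdot\nu_0=d'\cdot\nu_0>0$. So there is a $\delta>0$ such that $(d+d')\cdot x\leq h-\delta$ on the compact part of $\p D$ where $d'\cdot\nu\leq0$. This part contributes at most $e^{\kappa(h-\delta)+o(\kappa)}$ in modulus to \eqref{eq:laplace}. On the rest of $\p D$ the integrand is nonnegative.

Let $x_0$ be a maximum point. The half-space $H:=\{(x-x_0)\cdot\nu_0>0\}$ lies in $D^e$. Let $U^*$ be the composition of $U$ with the reflection in $\p H$. The solution $u^s+U^*$ equals $u\geq0$ on $\p H$, and its lower limit at infinity is nonnegative. Hence it is nonnegative in $H$, that is, $u\geq U-U^*$ there. In particular,
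\[
u(x_0+\nu_0/\kappa)\geq2\sinh(d\cdot\nu_0)\,U(x_0).
\]
Flatten $\p D$ near $x_0$, reflect $u$ evenly, and dilate by $\kappa$. On any fixed ball, and for large $\kappa$, this gives a nonnegative weak solution of a divergence form equation whose coefficients are bounded and elliptic uniformly in $\kappa$. Harnack's inequality \cite[Theorem 8.20]{GT} then gives $u\geq cU(x_0)$ at the points of $\p D$ within distance $1/\kappa$ of $x_0$, with $c>0$ independent of $\kappa$. These points contribute at least $c'\kappa^{-1}e^{\kappa h}$ to \eqref{eq:laplace}, with $c'>0$. This proves the lower bound.
\end{proof}

The last lemma of this section is needed only for Theorem~\ref{thm:back}. The idea of locating purely imaginary resonances by comparison with balls is due to Lax and Phillips \cite{LP}.

\begin{lem}\label{le:resonance}
Let $\overline D\subset B_R$ and $k=-i\tau/R$ with $1<\tau\leq7/4$. Then $k\notin Z$ and $\dim\ker\Lcal(k)\leq1$. If moreover $B_{4R/7}\subset D$, then $\dim\ker\Lcal(k)=1$ for at least one such $\tau$.
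\end{lem}

\begin{proof}
We have $z=-\tau$ in \eqref{eq:dtn}, so
\[
R\lambda_0=\tau-1,\qquad R\lambda_1=\tau-1+\frac1{\tau-1}\geq2,\qquad
R\lambda_2=\frac{\tau^3-4\tau^2+9\tau-9}{\tau^2-3\tau+3}.
\]
The last denominator is $\vartheta_2>0$. The numerator is increasing and equals $-9/64$ at $\tau=7/4$. Thus $\lambda_2<0$, which means that $\vartheta_3>2\vartheta_2$. By \eqref{eq:bessel} and induction, $\vartheta_{l+1}>(2l+1)\vartheta_l>0$ for $l\geq3$. Hence $k\notin Z$, and $\lambda_l<0$ for all $l\geq2$.

Put $\kappa:=\tau/R$. On real functions, $a_k$ is a closed semibounded quadratic form in $L^2(\Omega)$ with domain $H^1(\Omega)$. Its eigenvalues $\mu_1(\tau)\leq\mu_2(\tau)\leq\cdots$ are given by the min-max principle and depend continuously on $\tau\in(1,7/4]$.

If $\Pi_0u=\Pi_1u=0$, then $a_k(u,u)\geq\kappa^2\|u\|_{L^2(\Omega)}^2$. These are four linear conditions, so $\mu_5>0$. If $u=b\cdot x$ with $b\in\RR^3\setminus\{0\}$, then enlarging $\Omega$ to $B_R$ gives
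\begin{equation}\label{eq:linear}
a_k(u,u)\leq\frac{4\pi R^3}3\,|b|^2\Big(1+\frac{\tau^2}5-R\lambda_1\Big)<0.
\end{equation}
So $\mu_3<0$. Only $\mu_4$ can vanish, and $\dim\ker\Lcal(k)\leq1$.

On the subspace $\Pi_1u=0$, which has codimension three, we have
\[
a_k(u,u)\geq\int_\Omega(|\nabla u|^2+\kappa^2u^2)\,dx-\frac{\tau-1}R\int_Su^2\,ds.
\]
By the trace theorem, $\mu_4(\tau)>0$ when $\tau$ is close to $1$.

Now suppose that $B_{4R/7}\subset D$, and take $\tau=7/4$. Let $\tilde a_k$ be the form that belongs to the obstacle $B_{4R/7}$. Then $a_k(u,u)\leq\tilde a_k(u,u)$. The function $g:=e^{\kappa r}/r$ is $k$-outgoing, and $\p_rg=0$ at $r=1/\kappa=4R/7$. So $g$ lies in the kernel of $\tilde a_k$. Since \eqref{eq:linear} also holds for $\tilde a_k$, both forms are nonpositive on the span of $g,x_1,x_2,x_3$. Hence $\mu_4(7/4)\leq0$, and $\mu_4$ has a zero in $(1,7/4]$.
\end{proof}

\section{Unique recovery results}

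From now on $D_1$ and $D_2$ are two obstacles whose closures lie in $B_R$. A superscript $(j)$ marks the quantities that belong to $D_j$. By \eqref{eq:T}, an equality of scattering data for $k\in I$ continues meromorphically to $\CC\setminus Z$. In particular, it holds for all $k$ with $\operatorname{Im}k\geq0$.

Each of our proofs ends with the following lemma. It is Schiffer's classical argument \cite{CK}, which is applied to static Neumann potentials in \cite{LiuLiu,DLL}. The region between two smooth boundaries can be irregular, so we use sets of finite perimeter, as in \cite{Ramm}.

\begin{lem}\label{le:energy}
Let $\kappa\geq0$. For $j=1,2$, let $w_j\in C^\infty(\overline{D_j^e})$ be a nonconstant solution of $\Delta w_j=\kappa^2w_j$ with $\p_\nu w_j=0$ on $\p D_j$. If $w_1=w_2$ outside $B_R$, then $D_1=D_2$.
\end{lem}

\begin{proof}
Let $G$ be the unbounded component of $D_1^e\cap D_2^e$. By analyticity $w_1=w_2$ in $G$, and by continuity $\nabla w_1=\nabla w_2$ on $\p G$.

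Suppose that $D_1\neq D_2$. Each obstacle is the interior of its closure, so we may assume that $D_2\setminus\overline{D_1}\ne\emptyset$. The bounded open set $W:=D_1^e\setminus\overline G$ contains $D_2\setminus\overline{D_1}$, and
\[
\p W\subset\p D_1\cup(\p G\cap\p D_2).
\]
Hence $\p W$ has finite area, and $W$ has finite perimeter. At almost every point of the reduced boundary $\p^*W$ that lies on $\p D_j$, the measure theoretic normal $\nu_W$ is normal to $\p D_j$. This is the locality of approximate tangent planes; see \cite{AFP} for these facts. It follows that $\nu_W\cdot\nabla w_1=0$ almost everywhere on $\p^*W$. We extend $w_1$ smoothly to $\RR^3$ and apply the Gauss--Green theorem:
\[
\int_W\big(|\nabla w_1|^2+\kappa^2|w_1|^2\big)dx=\int_{\p^*W}\overline{w_1}\,\nu_W\cdot\nabla w_1\,ds=0.
\]
So $\nabla w_1$ vanishes in $W$. By analyticity it vanishes in the connected set $D_1^e$, which is a contradiction.
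\end{proof}

Applying Lemma~\ref{le:rellich} to $\psi^{(1)}-\psi^{(2)}$, and Lemma~\ref{le:energy} to $w_j=x_1+\psi_1^{(j)}$, we see that
\begin{equation}\label{eq:chain}
p^{(1)}=p^{(2)}\ \mbox{on }\Ccal\quad\Longrightarrow\quad
\psi^{(1)}=\psi^{(2)}\ \mbox{outside }B_R\quad\Longrightarrow\quad D_1=D_2.
\end{equation}

We also need two elementary facts about complex directions. First, a holomorphic function on the connected group $SO(3,\CC)$ that vanishes on its real form $SO(3)$ vanishes identically. The group $SO(3,\CC)$ acts transitively on the pairs $(a,a')$ of vectors in $\CC^3$ with a given nonsingular Gram matrix, as one sees from the basis $a,a',a\times a'$. Hence the following principle holds.
\begin{enumerate}
\item[(P)] If an entire function of $(a,a')$ vanishes on all real pairs with a given positive definite Gram matrix, then it vanishes on all complex pairs with that Gram matrix.
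\end{enumerate}

Second, let $\zeta\in\Ccal$ and $b\in\zeta^\perp$ with $b\cdot b=1$. The dot product is nondegenerate on the plane $b^\perp$, which contains $\zeta$. So there is a $\zeta^*\in\Ccal$ with $\zeta^*\cdot b=0$ and $\zeta^*\cdot\zeta=1/2$. We define
\begin{equation}\label{eq:eta}
\eta_k:=\zeta-k^2\zeta^*,\qquad\mbox{so that}\qquad \eta_k\cdot\eta_k=-k^2,\quad \eta_k\cdot b=0.
\end{equation}

\subsection{Recovery at a nonzero bistatic angle}

\begin{thm}\label{thm:angle}
Let $0<\alpha<\pi$, and let $I\subset(0,\infty)$ be a nonempty open interval. If two sound-hard obstacles satisfy
\[
A^{(1)}(d,d',k)=A^{(2)}(d,d',k)
\]
for all $k\in I$ and all $d,d'\in\Sph$ with $d\cdot d'=\cos\alpha$, then $D_1=D_2$.
\end{thm}

\begin{proof}
Put $c:=\cos\alpha\in(-1,1)$, and let $k>0$. We apply \eqref{eq:AT} and (P) at the wavenumbers $k$ and $-k$. This gives
\begin{equation}\label{eq:equal}
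T^{(1)}_{\pm k}(e_\eta,e_{\eta'})=T^{(2)}_{\pm k}(e_\eta,e_{\eta'})
\end{equation}
for all $\eta,\eta'\in\CC^3$ such that
\begin{equation}\label{eq:gram}
\eta\cdot\eta=\eta'\cdot\eta'=-k^2,\qquad \eta\cdot\eta'=-ck^2.
\end{equation}
Fix $\zeta$, $b$ and $\zeta^*$ as in \eqref{eq:eta}, and take $\eta=\eta_k$. We choose $\eta'$ in two ways.

Both vectors $\eta'_\pm:=\pm ikb-2ck^2\zeta^*$ satisfy \eqref{eq:gram}. As $k\to0$,
\[
e_{\eta_k}\to e_\zeta,\qquad \frac{e_{\eta'_+}-e_{\eta'_-}}{2ik}\to b\cdot x\qquad\mbox{in } C^1_{loc}(\RR^3).
\]
By \eqref{eq:equal} and the first assertion of Lemma~\ref{le:radiative}, we have $b\cdot p^{(1)}(\zeta)=b\cdot p^{(2)}(\zeta)$. The admissible vectors $b$ span $\zeta^\perp$. Therefore
\begin{equation}\label{eq:parallel}
p^{(1)}(\zeta)-p^{(2)}(\zeta)=f(\zeta)\,\zeta,\qquad\zeta\in\Ccal,
\end{equation}
for a scalar holomorphic function $f$ on $\Ccal$. In particular, $\zeta\cdot p^{(1)}=\zeta\cdot p^{(2)}$ on $\Ccal$.

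Next let $\sigma^2=2c-2$. The vector $\eta':=\zeta+\sigma kb-(2c-1)k^2\zeta^*$ also satisfies \eqref{eq:gram}, and it tends to $\zeta$. We subtract the two equalities \eqref{eq:equal}, divide by $k^3$, and use \eqref{eq:radiative}. The result is
\begin{equation}\label{eq:square}
p^{(1)}(\zeta)\cdot p^{(1)}(\zeta)=p^{(2)}(\zeta)\cdot p^{(2)}(\zeta),\qquad\zeta\in\Ccal.
\end{equation}
From \eqref{eq:parallel} and \eqref{eq:square} we get
\[
0=\big(p^{(1)}-p^{(2)}\big)\cdot\big(p^{(1)}+p^{(2)}\big)=2f\;\zeta\cdot p^{(1)}\quad\mbox{on }\Ccal.
\]
Since $\Ccal$ is a connected complex manifold, one of the two factors vanishes identically. If $f=0$, then $D_1=D_2$ by \eqref{eq:chain}.

It remains to treat the case $\zeta\cdot p^{(1)}=\zeta\cdot p^{(2)}=0$ on $\Ccal$. The sums $d+d'$ with $d\cdot d'=c$ fill a sphere of positive radius about the origin. By Lemma~\ref{le:hull}, the sets $\overline{D_1}$ and $\overline{D_2}$ therefore have the same convex hull $K$. Let $x_0$ be a point of $K$ farthest from the origin. It is an extreme point of $K$, so it lies on both boundaries. Each $\p D_j$ touches the sphere $\{|x|=|x_0|\}$ from the inside at $x_0$. Hence $\p D_j$ is strictly convex in a neighbourhood of $x_0$, and the part of $\overline{D_j}$ outside this neighbourhood has positive distance from the tangent plane at $x_0$. It follows that the tangent planes of $\p D_j$ at points close to $x_0$ support $K$. Thus $\p D_1$, $\p D_2$ and $\p K$ share a connected open piece $\Gamma$ around $x_0$.

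The function $\psi^{(1)}-\psi^{(2)}$ is harmonic in $\RR^3\setminus K$. It is constant on $\Gamma$ by Lemma~\ref{le:extremal}, and its normal derivative on $\Gamma$ is $-\nu+\nu=0$. By uniqueness for the Cauchy problem it is constant in $\RR^3\setminus K$. It tends to zero at infinity, so it vanishes. Now \eqref{eq:chain} gives $D_1=D_2$.
\end{proof}

\subsection{Recovery from the backscattering of difference beams}

Let $d,b\in\Sph$ be orthogonal, and put $d_s:=d\cos s+b\sin s$. The \emph{difference beam} with axis $d$ and orientation $b$ is the incident field
\[
U(x)=\p_s\,e^{ikd_s\cdot x}\big|_{s=0}=ik\,(b\cdot x)\,e^{ikd\cdot x}.
\]
It models a distant transducer whose two halves are driven in opposite phase. The echo that the same transducer records is
\[
E(d,b,k):=\p_s\p_tA(d_s,d_t,k)\big|_{s=t=0}=T_k(U,U).
\]

\begin{thm}\label{thm:beam}
Let $I\subset(0,\infty)$ be a nonempty open interval. If two sound-hard obstacles satisfy
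\[
E^{(1)}(d,b,k)=E^{(2)}(d,b,k)
\]
for all $k\in I$ and all orthogonal $d,b\in\Sph$, then $D_1=D_2$.
\end{thm}

\begin{proof}
Take $\zeta$, $b$ and $\eta_k$ as in \eqref{eq:eta}, and put $U_k:=(b\cdot x)e_{\eta_k}$. The pairs $(\pm\eta_k/(ik),b)$ have the identity as their Gram matrix. So (P) gives $T^{(1)}_{\pm k}(U_k,U_k)=T^{(2)}_{\pm k}(U_k,U_k)$ for $k>0$. As $k\to0$, $U_k$ tends to $(b\cdot x)e_\zeta$. The dipole moment of this function is $\p_bp(\zeta)$, where $\p_b:=b\cdot\nabla_\zeta$. Lemma~\ref{le:radiative} yields
\begin{equation}\label{eq:isometric}
\p_bp^{(1)}(\zeta)\cdot\p_bp^{(1)}(\zeta)=\p_bp^{(2)}(\zeta)\cdot\p_bp^{(2)}(\zeta).
\end{equation}
By homogeneity and continuity in $b$, this holds for all $\zeta\in\Ccal$ and all $b\in\zeta^\perp$. In other words, the two maps $p^{(j)}:\Ccal\to\CC^3$ induce the same complex metric. We show that they are equal.

Replace $\zeta$ by $t\zeta$ and let $t\to0$. By \eqref{eq:M}, we get $M^{(1)}b\cdot M^{(1)}b=M^{(2)}b\cdot M^{(2)}b$. Every $b\in\CC^3$ is orthogonal to some $\zeta\in\Ccal$, so the two matrices have the same square. They are positive definite, and hence $M^{(1)}=M^{(2)}=:M$.

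Suppose that $p^{(1)}-p^{(2)}$ does not vanish identically on $\Ccal$. Let $q$ be its homogeneous Taylor term of least degree that does not vanish identically on $\Ccal$. Its degree $m$ is at least $2$. The terms of lower degree vanish on $\Ccal$ together with their tangential derivatives. Write \eqref{eq:isometric} as
\[
\p_b\big(p^{(1)}-p^{(2)}\big)\cdot\p_b\big(p^{(1)}+p^{(2)}\big)=0,
\]
evaluate it at $t\zeta$, and take the coefficient of $t^{m-1}$. For $v:=Mq$ this gives
\begin{equation}\label{eq:killing}
b\cdot\p_bv(\zeta)=0,\qquad \zeta\in\Ccal,\quad b\in\zeta^\perp.
\end{equation}
With $b=\zeta$, Euler's identity shows that $\zeta\cdot v=0$ on $\Ccal$. We differentiate this in the tangent direction $b$, and we also polarise \eqref{eq:killing} in the pair $b,\zeta$. The two results are
\[
b\cdot v+\zeta\cdot\p_bv=0,\qquad m\,b\cdot v+\zeta\cdot\p_bv=0.
\]
Since $m\neq1$, we have $b\cdot v=0$ for all $b\in\zeta^\perp$. Hence $v=f\zeta$ for a holomorphic function $f$ on $\Ccal$. Then \eqref{eq:killing} becomes $f\,b\cdot b=0$, so $f=0$. Thus $q=0$ on $\Ccal$, contrary to its choice. We conclude that $p^{(1)}=p^{(2)}$ on $\Ccal$, and \eqref{eq:chain} gives $D_1=D_2$.
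\end{proof}

\begin{rem}
Theorem~\ref{thm:beam} remains true if each $D_j$ is embedded in an unknown medium. Let the equation be $\Delta u+k^2n_ju=0$, where $n_j$ is bounded and independent of $k$, $\operatorname{Im}n_j\geq0$, and $n_j-1$ has compact support in $B_R$. We insert $n_j$ in the form $a_k$ and in the integral of $u$ over $\Omega$ in the proof of Lemma~\ref{le:radiative}. Nothing else changes, because the proof uses \eqref{eq:Tbdry} and Lemma~\ref{le:energy} only at $k=0$. As in \cite{LiuLiu,DLL}, the point is that the static potentials do not depend on the medium.
\end{rem}

\subsection{Recovery from the backscattering of plane waves}

Here we use a pole of the data in place of the point $k=0$. Residues of monostatic data are also used in \cite{XLiu}, for an interior problem.

\begin{thm}\label{thm:back}
Let $D_1$ be a sound-hard obstacle that contains an open ball of radius $\rho$, and whose closure lies in the concentric open ball of radius $7\rho/4$. Let $D_2$ be any sound-hard obstacle, and let $I\subset(0,\infty)$ be a nonempty open interval. If
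\[
A^{(1)}(d,d,k)=A^{(2)}(d,d,k)
\]
for all $k\in I$ and all $d\in\Sph$, then $D_1=D_2$.
\end{thm}

\begin{proof}
A common translation multiplies both amplitudes by the same factor. So we may assume that the balls are centred at the origin. By Lemma~\ref{le:hull} with $d'=d$, the sets $\overline{D_1}$ and $\overline{D_2}$ have the same convex hull. We can therefore take $R=7\rho/4$ for both obstacles. By Lemma~\ref{le:resonance}, there is a $k_0=-i\kappa\notin Z$ with $\kappa>0$ such that
\[
\dim\ker\Lcal^{(1)}(k_0)=1,\qquad \dim\ker\Lcal^{(2)}(k_0)\leq1.
\]

Consider any obstacle for which $\ker\Lcal(k_0)$ is spanned by one function $w\neq0$. Near $k_0$ we have
\[
\Lcal(k)^{-1}=(k-k_0)^{-m}\big(C+\Ocal(k-k_0)\big),\qquad m\geq1,\quad C\neq0.
\]
The operator $C$ is symmetric and $\Lcal(k_0)C=0$. Hence $C\ell=\gamma\,\ell(w)\,w$ for a constant $\gamma\neq0$. By \eqref{eq:T} and \eqref{eq:AT},
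\begin{equation}\label{eq:pole}
\lim_{k\to k_0}(k-k_0)^mA(d,d,k)=\gamma F(d)^2,\qquad F(d):=[w,e_{ik_0d}].
\end{equation}
The function $F$ is real analytic on $\Sph$. It is not identically zero, by Lemma~\ref{le:rellich} and unique continuation.

This applies to $D_1$, so the common data have a pole at $k_0$ for some $d$. By \eqref{eq:T}, the operator $\Lcal^{(2)}(k_0)$ is not invertible. It is Fredholm of index zero, so its kernel is one-dimensional, and \eqref{eq:pole} applies to $D_2$ as well. The two orders $m$ must agree, and
\[
\gamma^{(1)}\big(F^{(1)}\big)^2=\gamma^{(2)}\big(F^{(2)}\big)^2\quad\mbox{on }\Sph.
\]
By analyticity, $F^{(1)}$ is a constant multiple of $F^{(2)}$. After rescaling $w^{(2)}$, Lemma~\ref{le:rellich} gives $w^{(1)}=w^{(2)}$ outside $B_R$. These are nonzero solutions of $\Delta w=\kappa^2w$, so they are not constant. Lemma~\ref{le:energy} gives $D_1=D_2$.
\end{proof}

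We close with a comment on the case that remains open. Since $A$ is symmetric in $d$ and $d'$, two obstacles have the same plane-wave backscattering data exactly when $A^{(1)}-A^{(2)}=\Ocal(|d-d'|^2)$ for each $k\in I$. Theorem~\ref{thm:beam} shows that $D_1=D_2$ as soon as this difference is $o(|d-d'|^2)$. Under the weaker condition, Lemma~\ref{le:radiative} still gives \eqref{eq:square}. But that is one equation for the three components of $p$, and we do not know whether it determines the obstacle.

\end{document}
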